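\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[bookmarks]{hyperref}

\newcommand\LL{\mathcal L}
\newcommand\OO{\mathcal O}
\newcommand\E{\mathcal E}
\newcommand\RR{\mathcal R}
\newcommand\KK{\mathcal K}
\newcommand\DD{\mathcal D}
\newcommand\M{\mathcal M}
\newcommand\X{\mathcal X}
\newcommand\Z{\mathcal Z}
\newcommand\PP{\mathbb P}
\newcommand\QQ{\mathbb Q}
\newcommand\fa{\mathfrak a}
\newcommand\Xan{X^{\mathrm{an}}}
\newcommand\Xval{X^{\mathrm{val}}}
\newcommand{\LCM}{\lambda_{\operatorname{CM}}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Wr}{Wr}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
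\newtheorem{example}[equation]{Example}
\newtheorem{rmk}[equation]{Remark}

\title{Positivity of the CM line bundle in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a reduced equidimensional polarised scheme, over an algebraically closed field of any characteristic, is K-semistable if and only if the CM line has non-negative degree on every complete curve through it in every flat family. One such fibre also makes the CM line pseudoeffective. There is no further condition on the singularities, the polarisation or the other fibres. We obtain the optimal lower bound for the CM degree on the unstable locus as well, and show by example that reducedness cannot be dropped.
\end{abstract}

\maketitle

\section{Introduction}

The CM line bundle is the expected polarisation on moduli spaces of K-stable varieties, although no positivity is visible in its definition. Fine and Ross \cite{FR} proved over $\mathbb C$ that one asymptotically Hilbert semistable fibre makes it pseudoeffective, and non-negative on curves through that fibre. The natural hypothesis is the weaker one of K-semistability. This is certainly necessary, since a test configuration is a family over $\PP^1$ whose CM degree is its Donaldson--Futaki invariant. Sufficiency has been proved in characteristic zero for Fano varieties \cite{CP,XZ} and for specially K-semistable varieties \cite{Hat2}, by methods which rest on resolution of singularities and on positivity of direct images. The first tool is not available in positive characteristic, and the second fails there.

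We prove sufficiency for every reduced equidimensional fibre, every polarisation and every characteristic (Theorem \ref{thm:positivity}). This follows from a statement with no stability hypothesis (Theorem \ref{thm:approx}): a family over a curve can be replaced by test configurations for any one of its reduced equidimensional fibres, with asymptotically the same norm and no larger CM degree.

After recalling the CM line, we use Taylor expansions to control log discrepancies without a resolution. We then show, using Wronskians of high order, that the CM degree of a family bounds the entropy of a measure on the valuations of a fibre. Combining the two gives the theorems, which we compare with earlier work in Remark \ref{rmk:earlier}. We finish with a non-reduced K-semistable curve that lies in a family of negative CM degree.
\vspace{4mm}

{\bf Notation and Conventions: } We work over an algebraically closed field $k$ of arbitrary characteristic, and write line bundles additively. A \emph{family} is a flat projective morphism $\pi\colon\X\to B$ of relative dimension $n\ge1$ with a relatively ample $\QQ$-line bundle $\LL$. A bar denotes normalisation. On a reducible scheme, volumes and intersection numbers are summed over the components.

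\section{The CM line bundle and test configurations}

Write the Hilbert polynomial of the fibres of a family as $a_0m^n+a_1m^{n-1}+\cdots$, and put $\mu=2a_1/a_0$ and $V=n!\,a_0$. For $m\gg0$ there is the Knudsen--Mumford expansion $\det\pi_*(m\LL)=\sum_{i=0}^{n+1}\binom mi\lambda_i$, and the CM line \cite{PT,FR} is
$$\LCM=(\mu+n(n+1))\lambda_{n+1}-2(n+1)\lambda_n.$$
It commutes with base change, is homogeneous of degree $n$ in $\LL$, and is unchanged when $\LL$ is twisted by a bundle from the base. If the base is a smooth projective curve $C$ and $\deg\pi_*(m\LL)=b_0m^{n+1}+b_1m^n+\cdots$, then
\begin{equation}\label{eq:weights}
\deg\LCM=2(n+1)!\,(a_1b_0/a_0-b_1).
\end{equation}
Suppose that $\X$ is reduced and of pure dimension. For a prime divisor $P\subset\X$ let $\delta_P$ be the length of $\bar\OO_P/\OO_P$. Then asymptotic Riemann--Roch on $\bar\X$ \cite[Appendix A]{BHJ} gives
\begin{equation}\label{eq:intersection}
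\deg\LCM=\mu\LL^{n+1}+(n+1)\Big(K_{\bar\X/C}\cdot\LL^n+2\sum_P\delta_P\,\LL^n\cdot P\Big).
\end{equation}
If $F$ is a fibre, let $\tau$ be the supremum of those $x\in\QQ$ for which a positive multiple of $\LL-xF$ has a non-zero section. The \emph{norm} of the family is
$$J(\X,\LL)=(n+1)V\tau-\LL^{n+1}.$$

\begin{defn}
A \emph{test configuration} for $(X,L)$ is a $\mathbb G_m$-equivariant family over $\PP^1$ which is equivariantly trivial, with fibre $(X,L)$, over $\PP^1\setminus\{0\}$. We call $(X,L)$ \emph{K-semistable} if $\deg\LCM\ge0$ for all of its test configurations.
\end{defn}

We use the valuative description of test configurations from \cite{BHJ,BJ}. For the rest of this section and in the next, $k$ is countable, $X$ is reduced of pure dimension $n$, and $L$ is very ample. We put $R_m=H^0(X,mL)$ and $R=\bigoplus R_m$, and assume that $R_1$ generates $R_m$ for $m\geq1$.

Let $\Xan$ be the Berkovich space of semivaluations on $X$ trivial on $k$. It is compact and metrisable. Let $\Xval\subset\Xan$ consist of the valuations of the fields $k(Y)$, for $Y$ a component of $X$. A valuation is \emph{divisorial} if it is $c\ord_E$ with $c\in\QQ_{\ge0}$; this includes the trivial valuation of each component. Sections of line bundles are evaluated at $v$ using a trivialisation at the centre of $v$. An \emph{FS function} for $L$ is a function
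$$\psi(v)=\max_i\frac{\lambda_i-v(s_i)}{m_i}$$
on $\Xan$, given by finitely many $s_i\in R_{m_i}$ without common zero and weights $\lambda_i\in\QQ$. It is continuous and attains its maximum at a trivial valuation. The same definition applies to other line bundles.

Let $t$ be the coordinate on $\PP^1$. A \emph{model} is a normal equivariant projective modification, over $0$, of $X'\times\PP^1$, where $X'\to X$ is normal, projective and birational. A component $E$ of the central fibre, of multiplicity $b_E$, restricts to a divisorial valuation $v_E=b_E^{-1}\ord_E$ on $X$. For a line bundle $H$ on $X'$ and a rational linear combination $f$ of FS functions, put
$$H(f)=H+\sum_Eb_Ef(v_E)E.$$
On all sufficiently high models this is $\QQ$-Cartier and compatible with pull-back. The sections of $mH(f)$ are spanned by the $st^{-\lambda}$ with $s\in H^0(X',mH)$, $\lambda\ge0$ and $\lambda-v(s)\le mf(v)$ for all $v$. If $\psi\ge0$ is an FS function then $L(\psi)$ is semiample. Set
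$$\E(\psi)=L(\psi)^{n+1},\qquad \MA(\psi)=\sum_Eb_E\,(L(\psi)^n\cdot E)\,\delta_{v_E}.$$
The measure $\MA(\psi)$ has mass $V$, and $(H(f)-H(0))\cdot L(\psi)^n=\int f\,d\MA(\psi)$. If $\xi\in R_c$ is not a zero divisor and $0\le\psi\le M$, then discarding the horizontal part of the divisor of $\xi$ gives
\begin{equation}\label{eq:cln}
\int v(\xi)\,d\MA(\psi)\le cL(0)\cdot L(\psi)^n\le cnMV.
\end{equation}

By a \emph{filtration} we mean a multiplicative filtration of $R$ whose order function $\chi$ takes rational values in $[0,O(m)]$ on $R_m\setminus\{0\}$. Its volume and its FS functions are
$$\vol\chi=\limsup_m\frac{(n+1)!}{m^{n+1}}\sum_{\lambda\in\mathbb N}\dim\{s\in R_m:\chi(s)\ge\lambda\},\qquad
\varphi_r(v)=\max_{s\in R_r\setminus0}\frac{\chi(s)-v(s)}r .$$
The $\varphi_r$ increase as $r$ runs through the factorials. For $f\ge0$ as above, the filtration $\chi_f(s)=\inf_v(v(s)+mf(v))$ has volume $\vol L(f)$, because $R_m$ has codimension $O(m^{n-1})$ in $H^0(\bar X,mL)$.

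We need four standard facts, all valid in any characteristic.

\smallskip
\noindent{\bf (A)} \emph{Concavity} \cite{BJ}. For FS functions, $\E(\psi')-\E(\psi)\le(n+1)\int(\psi'-\psi)\,d\MA(\psi)$.

\smallskip
\noindent{\bf (B)} \emph{Rees valuations} \cite[\S5]{BHJ}. For an FS function $\psi$, the infimum defining $\chi_\psi(s)$ is attained at an atom of $\MA(\psi)$. Each atom is, for some $s$, the only atom at which it is attained. Suppose that $\psi$ is defined by a spanning set of $R_r$ with integer weights. Then, by finiteness of integral closure, each $s\in R_{rm}$ is a combination of monomials in this set of weight at least $\chi_\psi(s)-O(1)$, uniformly in $m$.

\smallskip
\noindent{\bf (C)} \emph{Fujita approximation} \cite[Theorem 5]{KK}. The volume of any graded linear series on a projective variety is the supremum of the normalised volumes of its subseries generated in one degree. Apply this to the series spanned by the $st^{-\lambda}$, $0\le\lambda\le\chi(s)$, on each component of $X\times\PP^1$. It gives $\lim\E(\varphi_{r!})\ge\vol\chi$ for every filtration.

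\smallskip
\noindent{\bf (D)} \emph{Siu's inequality} \cite[Theorem 2.2.15]{Laz}. For nef classes, $\vol(\alpha-\beta)\ge\alpha^{n+1}-(n+1)\alpha^n\cdot\beta$. So if $0\le\psi\le M$ and $\gamma$ is a difference of nef classes on a model, then
$$\vol(L(\psi)+\epsilon\gamma)\ge\E(\psi)+(n+1)\epsilon\,\gamma\cdot L(\psi)^n-O(\epsilon^2).$$
The error depends only on $M$ and on upper bounds for the two nef classes.

\begin{lem}\label{lem:continuity}
Fix $M$ and a line bundle $H$ on $X'$. For FS functions $0\le\psi\le\psi'\le M$, the difference $H(0)\cdot(L(\psi')^n-L(\psi)^n)$ tends to zero uniformly as $\E(\psi')-\E(\psi)\to0$.
\end{lem}

\begin{proof}
We may assume that $X$ is irreducible and $H$ is ample. Put $\alpha=L(\psi+1)$ and $\beta=L(\psi'+1)$; adding $1$ changes neither difference. All the numbers $\alpha^i\cdot\beta^{n+1-i}$ lie between $\alpha^{n+1}\ge(n+1)V$ and $\beta^{n+1}$, so their ratios tend to $1$. Diskant's inequality \cite[Theorem 1.1]{Cut} then shows that $\alpha-\rho\beta$ is pseudoeffective for some $\rho\to1$. Hence $\rho^nH(0)\cdot\beta^n\le H(0)\cdot\alpha^n\le H(0)\cdot\beta^n$, and the last term is bounded.
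\end{proof}

\section{Log discrepancies and Taylor series}

Fix finitely many rational top forms $\eta_i$ with values in some $cL$, which generate $\omega_X\otimes cL$ at the smooth points and at the codimension one points of $X$. On a suitable $X'$ they generate a line bundle $K+cL$. This defines $v(\eta)$ for any rational section $\eta$ of $aL+\kappa K$. For $y=(y_1,\dots,y_n)$ in $k(Y)^\times$ write $\dlog y=\bigwedge dy_i/y_i$. For a valuation $v$ of $k(Y)$ set
$$A(v)=\sup_y\,(-v(\dlog y))\in(-\infty,+\infty].$$
This is the log discrepancy given by Temkin's K\"ahler seminorm \cite{Tem}. It is lower semicontinuous on $\Xval$. If $\eta$ generates $K$ at the centre of $\ord_E$, then $A(c\ord_E)=c(1+\ord_E\eta)$, where the order is that of $\eta$ as a form.

Call a prime divisor $P\subset\bar X$ \emph{singular} if it lies over the singular locus of $X$. In codimension one $\omega_X$ generates $\omega_{\bar X}(\text{conductor})$, so $A(\ord_P)\le0$ for singular $P$. Define
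$$\RR(\psi)=K(0)\cdot L(\psi)^n,\qquad
\M(\psi)=\mu\E(\psi)+(n+1)\Big(\RR(\psi)+\int A\,d\MA(\psi)\Big).$$

\begin{lem}\label{lem:DF}
Let $\psi\ge0$ be an FS function which, for each singular $P$, vanishes at a positive multiple of $\ord_P$. Then there are a test configuration and an integer $d\geq1$ with
$$\deg\LCM=d\,\M(\psi),\qquad J=d\,\big((n+1)V\max\psi-\E(\psi)\big).$$
\end{lem}

\begin{proof}
Replacing $\psi(v)$ by $d\psi(v/d)$ multiplies every term by $d$. So by (B) we may assume that $\chi_\psi$ is integer valued. Its Rees algebra is finitely generated and defines a test configuration $\Z$, whose polarisation pulls back to $L(\psi)$. The formula for $J$ is immediate.

As $\chi_\psi(s^l)=l\chi_\psi(s)$, the central fibre is reduced. For each of its components $E$, the valuation $\ord_E$ is monomial with respect to $v_E$ and $t$. So if $y$ is a system of coordinates adapted to $v_E$, then $\dlog y\wedge dt/t$ has a simple pole along $E$. It follows that $K(0)+\sum b_EA(v_E)E$ pushes forward to the sum of $K_{\bar\Z/\PP^1}$ and the horizontal conductor.

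Sections with $\chi_\psi>0$ vanish on every singular $P$. The closure of $P\times\mathbb G_m$ therefore has degree zero, so it contributes neither to the conductor term nor to the last sum in \eqref{eq:intersection}. Now \eqref{eq:intersection} gives the result.
\end{proof}

Suppose that $\dlog y\ne0$. Let $T\colon k(Y)\to k(Y)[[h_1,\dots,h_n]]$ be the unique homomorphism lifting the identity with $T(y_i)=y_i(1+h_i)$. Write $Tf=\sum_\alpha D_\alpha(f)h^\alpha$ and $\partial_i=y_i\,\partial/\partial y_i$. Put $c_0=1$ in characteristic zero and $c_0=np$ in characteristic $p$.

\begin{lem}\label{lem:taylor}
If $\delta=A(v)+v(\dlog y)$ is finite, then $v(D_\alpha f)\ge v(f)-c_0\delta|\alpha|$ for all $f$ and $\alpha$.
\end{lem}

\begin{proof}
We have $\delta\ge0$. Replacing $y_i$ by $f$ multiplies $\dlog y$ by $\partial_if/f$, so $v(\partial_if)\ge v(f)-\delta$. In characteristic zero this suffices, since $D_\alpha=\prod_i\binom{\partial_i}{\alpha_i}$.

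In characteristic $p$, write $f=\sum f_\beta^py^\beta$ with $0\le\beta_i<p$. The projection to the $\beta$-th term is $\prod_i(1-(\partial_i-\beta_i)^{p-1})$, so every term has valuation at least $v(f)-n(p-1)\delta$. Apply this to each $f_\beta$ and iterate. For $q=p^e$ we get $f=\sum g_\beta^qy^\beta$, with $0\le\beta_i<q$, and every term has valuation at least $v(f)-n(q-1)\delta$.

For $\alpha\ne0$ take the least such $q$ exceeding all the $\alpha_i$, so that $q\le p|\alpha|$. Then $D_\alpha$ is linear over $q$-th powers and $D_\alpha y^\beta=\binom\beta\alpha y^\beta$, and the bound follows.
\end{proof}

The next result is our substitute for retraction to the dual complex of a resolution.

\begin{prop}\label{prop:smoothing}
Let $v\in\Xval$ with $A(v)<\infty$, let $\varphi$ be an FS function and let $\epsilon>0$. There is a neighbourhood $U$ of $v$ in $\Xval$ such that for every divisorial $w\in U$ there is a divisorial $w'$ with
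$$w'(s)\le w(s)\ \text{ for all }s\in R_m,\ m\ge1,\qquad\varphi(w')=\varphi(w),\qquad A(w')\le A(v)+\epsilon.$$
\end{prop}

\begin{proof}
Choose $y$ and $\rho\in\QQ$ with $c_0(A(v)+v(\dlog y))<\rho<\epsilon/n$. For a valuation $w$ of $k(Y)$ put
$$w_*\Big(\sum f_\alpha h^\alpha\Big)=\inf_\alpha\,(w(f_\alpha)+\rho|\alpha|).$$
This is a valuation on the Tate algebra $\mathbb B_w$ of series, over the completion of $k(Y)$, whose terms tend to zero. By Lemma \ref{lem:taylor}, every $f\neq0$ satisfies
\begin{equation}\label{eq:small}
Tf\in\mathbb B_w\quad\text{and}\quad w_*(Tf-f)>w(f)
\end{equation}
at $w=v$. We claim that, for each fixed $f$, this persists for $w$ near $v$.

Let $Q(y,f)=0$ be the minimal equation of $f$ over $k[y]$, and let $f'\ne0$ be its derivative in the last variable. Let $f_j$ be the truncation of $Tf$ at order $j$, and expand
$$Q(y(1+h),f_j+\zeta)=\sum_iq_i\zeta^i,\qquad q_i\in k(Y)[h].$$
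As $j\to\infty$ the $q_i$ converge in $\mathbb B_v$, with $q_0\to0$ and $q_1\to Tf'$. Put $\ell=w_*(q_0)-w(f')$. For large $j$, the inequalities
\begin{gather*}
w_*(f_j-f)>w(f),\qquad \ell>w(f),\qquad w_*(q_1-f')>w(f'),\\
w_*(q_i)+(i-1)\ell>w(f')\quad(i\ge2)
\end{gather*}
hold at $w=v$. They involve finitely many rational functions, so they hold near $v$. For such $w$, the map $\zeta\mapsto-q_1^{-1}(q_0+\sum_{i\ge2}q_i\zeta^i)$ is a contraction of $\{\zeta\in\mathbb B_w:\zeta(0)=0,\ w_*(\zeta)\ge\ell\}$. Its fixed point is the unique formal root without constant term, namely $Tf-f_j$. This proves the claim.

Fix $x_0\in R_1$ which is non-zero on $Y$. Apply the claim to the non-zero functions among the following:
\begin{itemize}
\item $x/x_0$, for $x$ in a basis of $R_1$;
\item $s/x_0^m$, for the sections $s$ defining $\varphi$;
\item $\eta_i/(x_0^c\dlog y)$.
\end{itemize}
These generate $k(Y)$, so for $w$ near $v$ we obtain a valuation $w'=w_*\circ T$ of $k(Y)$. By \eqref{eq:small} it agrees with $w$ on the listed functions, hence on $x_0$, $\varphi$ and $\dlog y$. Taking constant terms shows that $w'\le w$ on polynomials in these functions, and hence on $R_m$.

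Since $T\partial_i=(1+h_i)\frac{\partial}{\partial h_i}T$, we have $w'(\partial_if/f)\ge-\rho$ for all $f\neq0$. Thus $A(w')\le-w(\dlog y)+n\rho$, which is at most $A(v)+\epsilon$ for $w$ near $v$.

Finally, if $w$ is divisorial then $w_*$ is an Abhyankar valuation with rational values on $k(Y)(h)$. The same holds on the finite extension generated by $T(k(Y))$. Restriction to a subfield preserves this property \cite[Lemma 4.1]{BHJ}, so $w'$ is divisorial.
\end{proof}

We next approximate the filtration defined by finitely many valuations, without increasing the entropy.

\begin{prop}\label{prop:regularise}
Let $S$ be a finite set of divisorial valuations containing the trivial ones, and let $u\colon S\to\QQ_{\ge0}$. Suppose that for each singular $P$ the set $S$ contains a positive multiple of $\ord_P$ at which $u=0$. Let $\psi_0\ge0$ be an FS function with $\psi_0\le u$ on $S$. Then there are FS functions $\psi_j\ge\psi_0$ with $\psi_j\le u$ on $S$, and numbers $m_w\ge0$ for $w\in S$, such that
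\begin{enumerate}
\item $\MA(\psi_j)\to\sum_Sm_w\delta_w$ in total variation, and if $m_w>0$ then $\psi_j(w)=u(w)$ for large $j$;
\item $\limsup\int A\,d\MA(\psi_j)\le\sum_Sm_wA(w)$.
\end{enumerate}
\end{prop}

\begin{proof}
After scaling, assume that $u$ and the valuations in $S$ are integer valued. Put $M=\max u$ and $\chi_S(s)=\min_{w\in S}(w(s)+mu(w))$, and let $\varphi_{S,r}$ be the FS functions of $\chi_S$. They are at most $u$ on $S$, and at least $\psi_0$ for sufficiently divisible $r$. We will choose $\psi_j\ge\varphi_{S,j!}$ with $\psi_j\le u$ on $S$. Any such choice has $0\le\psi_j\le M$, and $\liminf\E(\psi_j)\ge\vol\chi_S$ by (C).

\smallskip
\emph{Step 1: any such choice satisfies} (1). Take a model containing divisors $E_w$ with $v_{E_w}=w$; they have multiplicity one. Regard the $st^{-\lambda}$ with $s\in R_m$ and $\lambda\le\chi_S(s)$ as rational sections of $mL(u(w))$. Their restrictions to $E_w$ span a graded linear series $\Gamma_w$. Let $m_w$ be its volume. The associated graded ring of $\chi_S$ embeds in $\bigoplus_w\Gamma_w$, so $\sum m_w\ge V$.

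If $m_w>0$ and $\delta>0$, then by (C) some $\Gamma_{w,l}$ generates a subseries of volume at least $m_w-\delta$. For large $j$ the corresponding $st^{-\lambda}$ are sections of $lL(\psi_j)$. Hence $\psi_j(w)=u(w)$ and $L(\psi_j)^n\cdot E_w\ge m_w-\delta$. Since $\MA(\psi_j)$ has total mass $V$, this proves (1).

\smallskip
\emph{Step 2: the choice of $\psi_j$.} Cover the smooth locus of $X$ by finitely many dense smooth charts $\{\xi\ne0\}$, with $\xi\in R_e$. We choose each chart to carry invertible \'etale coordinates $y$ and a nowhere zero $x_0\in R_1$. Extend $T$ to $R[1/\xi]$ by $Tx_0=x_0$. By Eisenstein's theorem on algebraic power series, $D_\alpha(R_1)$ has denominator $\xi^{O(|\alpha|)}$. So after replacing $\xi$ by a power, $T_\alpha=\xi^{|\alpha|}D_\alpha$ maps $R_m$ to $R_{m+e|\alpha|}$. The map $s\mapsto\sum T_\alpha(s)h^\alpha$ is multiplicative. By Lemma \ref{lem:taylor} there is an integer $C_1\ge1$ with $w(T_\alpha s)\ge w(s)-C_1|\alpha|$ for all $w\in S$ and all charts.

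Start with a finite set of weighted sections $(s,\lambda)$ defining $\varphi_{S,j!}$. For every chart, adjoin $(T_\alpha s,\lambda-C_1|\alpha|)$ whenever the new weight is positive, and repeat. The weights drop, so the process stops at a finite set. Let $\psi_j$ be its FS function. The choice of $C_1$ gives $\psi_j\le u$ on $S$.

Let $v$ be an atom of $\MA(\psi_j)$ and fix a chart. For $s\in R_m$ put
$$\tilde v(s)=v(s)+m\psi_j(v),\qquad \tilde v'(s)=\min_\alpha\,(\tilde v(T_\alpha s)+C_1|\alpha|).$$
By Gauss's lemma $\tilde v'$ is a graded semivaluation, so it has the form $v'(s)+mx$ with $v'\in\Xan$ and $x\in\mathbb R$. Our set of sections is closed under the $T_\alpha$, and $\tilde v\ge0$. Hence $\tilde v'(s)\ge\lambda$ for all of its members, that is, $x\ge\psi_j(v')$. Therefore $\chi_{\psi_j}\le\tilde v'\le\tilde v$.

By (B), choose $\sigma$ such that $v$ is the only atom computing $\chi_{\psi_j}(\sigma)$. If $v(s)<\infty$ and $l\gg0$, then
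$$l\tilde v(\sigma)+\tilde v(s)=\chi_{\psi_j}(\sigma^ls)\le\tilde v'(\sigma^ls)\le l\tilde v(\sigma)+\tilde v'(s).$$
Thus $\tilde v'=\tilde v$. The terms with $|\alpha|=1$ now give $v(\partial_if/f)\ge-v(\xi)-eM-C_1$ for all rational functions $f\neq0$. Moreover $-v(\dlog y)\le O(v(\xi))$, since $\dlog y$ is a regular section of $K$ over the chart. Let $\fa$ be the ideal generated by the $\xi$, which cuts out the singular locus. Taking the best chart, we find $C_2$ independent of $j$ with
\begin{equation}\label{eq:crude}
A(v)\le C_2(1+v(\fa))\quad\text{for every atom $v$ of $\MA(\psi_j)$.}
\end{equation}

\smallskip
\emph{Step 3: proof of} (2). Take an integer $C_3\ge\max_Sw(\fa)$. Let $Z$ be the divisor of $\fa$ on a normal blowup of $X$, and put $\gamma=Z(-\min\{v(\fa),C_3\})$. This is the sum of an effective horizontal divisor over the singular locus and $\sum b_E(v_E(\fa)-C_3)^+E$. So
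$$\gamma\cdot L(\psi_j)^n\ge\int(v(\fa)-C_3)^+\,d\MA(\psi_j).$$

The sections of $m(L(\psi_j)+\epsilon\gamma)$ are spanned by elements $st^{-\lambda}$, where $s$ is a rational section of $mL$, regular on the smooth locus, and $w(s)+mu(w)\ge\lambda\ge0$ for $w\in S$. By the hypothesis on $S$, such an $s$ has no pole along any singular $P$, and so is regular on $\bar X$. Hence $\vol(L(\psi_j)+\epsilon\gamma)\le\vol\chi_S$.

By (D), $\limsup\gamma\cdot L(\psi_j)^n\le O(\epsilon)$ for every small $\epsilon>0$. Together with (1), this shows that the integral of $1+v(\fa)$ against $\MA(\psi_j)$ over the complement of $S$ tends to zero. Now (2) follows from \eqref{eq:crude}.
\end{proof}

\section{The CM degree as a bound for entropy}\label{sec:entropy}

Let $(\X,\LL)$ be a family over a smooth projective curve $C$ of genus $g$, with $k$ still countable. Suppose that the fibre $F=X$ over $b\in C$ is reduced of pure dimension $n$. Then $\X$ is reduced. It also has pure dimension. Indeed, let $x$ be a generic point of the intersection of $X$ with a component of $\X$. Then $\OO_{\X,x}$ has depth at most one, so $x$ is an associated point, hence a generic point, of $X$.

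After twisting by $F$ and taking a multiple, we assume that $\LL$ is an ample line bundle, that $L=\LL|_X$ is as in Section 2, and that $H^0(\X,\LL-F)\to R_1$ is surjective.

Let $\KK$ be the sum of $K_{\bar\X/C}$ and the conductor. In codimension one it is generated by the dualising sheaf $\omega_{\X/C}$. The colength of the conductor in $\bar\OO_P$ is at most $2\delta_P$, so \eqref{eq:intersection} gives
\begin{equation}\label{eq:cmbound}
\deg\LCM\ge\mu\LL^{n+1}+(n+1)\,\KK\cdot\LL^n.
\end{equation}
We take the forms $\eta_i$ to be the restrictions of global generators of $\omega_{\X/C}\otimes c\LL$. This is allowed, since $\X$ is Cohen--Macaulay at the smooth points and codimension one points of $X$.

Let $z$ be a local coordinate at $b$. A rational section $W$ of $aL+\kappa K$ on $X$ \emph{has weight} $\lambda\in\mathbb Z$ if
$$W=(z^{-\lambda}\tilde W)|_X\quad\text{for some }\tilde W\in H^0(\bar\X,a\LL+\kappa\KK-\lambda F).$$
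Weights add under products, and the $\eta_i$ have weight zero. For each $i\ge2g$ there is a function on $C$ whose only pole is at $b$ and has order $i$. So a section of weight $\lambda$ also has every weight $\le\lambda-2g$.

Let $I_{m,\lambda}\subset R_m$ be the image of $H^0(\X,m\LL-\lambda F)$. Define a filtration by
$$\{s\in R_m:\chi(s)\ge\lambda\}=\sum_{i\ge\lambda}I_{m,i}.$$
This space lies between $I_{m,\lambda}$ and $I_{m,\lambda-2g}$. Since $\sum_{\lambda\ge0}\dim I_{m,\lambda}=h^0(\X,m\LL)$, we have $\vol\chi=\LL^{n+1}$.

Let $\varphi_r$ be the FS functions of $\chi$, with $r$ running through the factorials, and put $\varphi=\sup\varphi_r$. Then $1\le\varphi_r\le\tau$ and $\max\varphi_r\to\tau$. Each $\varphi_r$ is defined by a basis of $R_r$ chosen from the spaces $I_{r,\lambda}$. The corresponding sections $st^{-i}$, $0\le i\le\lambda$, span a free subsystem of $|rL(\varphi_r)|$ which is birational onto its image. So $\E(\varphi_r)\le\vol\chi$, and by (C)
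$$\E(\varphi_r)\to\LL^{n+1}.$$

Pass to a subsequence along which $\RR(\varphi_r)\to\RR_\infty$ and $\nu_r=\MA(\varphi_r)$ converges weakly to a measure $\nu$. By \eqref{eq:cln} and the countability of $k$, the measure $\nu$ is carried by $\Xval$. Hence the convergence is also weak convergence on $\Xval$. For $r'\geq r$, (A) gives
$$0\le(n+1)\int(\varphi_{r'}-\varphi_r)\,d\nu_{r'}\le\LL^{n+1}-\E(\varphi_r).$$
Letting $r'$ and then $r$ tend to infinity, and using (A) once more, we obtain
\begin{equation}\label{eq:limit}
\int\varphi_r\,d\nu_r\to\int\varphi\,d\nu,\qquad \E(\psi)-\LL^{n+1}\le(n+1)\int(\psi-\varphi)\,d\nu
\end{equation}
for every FS function $\psi$.

On $\Xval$ define
$$\Theta(v)=\sup\frac{\lambda-v(W)-a\varphi(v)}{\kappa}.$$
The supremum is over the countably many sections $W$ of $aL+\kappa K$ of weight $\lambda$, with $a\ge0$ and $\kappa\ge1$. The $\eta_i$ show that $\Theta\ge-N_0$, where $N_0=\lceil c\tau\rceil$.

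\begin{lem}\label{lem:upper}
$\RR_\infty+\int\Theta\,d\nu\le\KK\cdot\LL^n$.
\end{lem}

\begin{proof}
By monotone convergence we may replace $\Theta$ by the maximum $\Theta_0$ of finitely many of its terms, including those given by the $\eta_i$. Fix an index $r_0$. Take powers of the sections involved, and multiply by all monomials of suitable degrees in the sections defining $\varphi_{r_0}$. We obtain sections $W_i$ of a single bundle $aL+\kappa K$, of weights $\lambda_i$, such that $\Psi=\max_i(\lambda_i-v(W_i))$ satisfies
$$(\Psi-a\varphi)/\kappa\ge\Theta_0-C_4(\varphi-\varphi_{r_0}),$$
with $C_4$ independent of $r_0$. So it suffices to prove that
\begin{equation}\label{eq:goal}
\kappa\RR_\infty+\int(\Psi-a\varphi)\,d\nu\le\kappa\,\KK\cdot\LL^n.
\end{equation}

Choose an integer $\ell$ with all $\lambda_i+\ell\ge0$, and put $\DD=a\LL+\kappa\KK+\ell F$. The $W_i$ generate a line bundle $H$ on a normal blowup of $X'$. With the weights $\lambda_i+\ell$ they define an FS function $\Psi_H\ge0$ for $H$. The sheaf $H$ contains $aL+\kappa K$, because we included the $\eta_i$. So $H(\Psi_H)$ is the sum of $(aL+\kappa K)(0)$, the vertical divisor $\sum b_E(\Psi+\ell)(v_E)E$, and an effective horizontal divisor. Therefore
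\begin{equation}\label{eq:mixed}
H(\Psi_H)\cdot L(\varphi_r)^n\ge a\E(\varphi_r)+\kappa\RR(\varphi_r)+\ell V+\int(\Psi-a\varphi_r)\,d\nu_r.
\end{equation}

Fix a rational $\epsilon>0$, and filter $H^0(\bar\X,m\LL+\epsilon m\DD)$ by order of vanishing along $F$. Consider products of $m/r$ sections defining $\varphi_r$ and $\epsilon m$ of the $W_i$. The $\lambda$-th graded piece contains every such product of total weight at least $\lambda+2g$. As before, these products give a free birational linear system on a model. Summing over $\lambda\ge0$ and using nefness,
$$\vol(\LL+\epsilon\DD)\ge\big(L(\varphi_r)+\epsilon H(\Psi_H)\big)^{n+1}\ge\E(\varphi_r)+(n+1)\epsilon\,H(\Psi_H)\cdot L(\varphi_r)^n.$$

For an upper bound, represent $\DD$ by an effective Weil divisor on $\bar\X$. Choose $\sigma\in H^0(\bar\X,l\LL)$ whose divisor is $\DD$ plus an effective divisor having no component in common with $\DD$. Multiplication by $\sigma^i$ embeds $H^0(m\LL+i\DD)/H^0(m\LL+(i-1)\DD)$ in $H^0(\DD,(m+li)\LL)$. Hence
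$$\vol(\LL+\epsilon\DD)\le\LL^{n+1}+(n+1)\epsilon(1+l\epsilon)^n\,\DD\cdot\LL^n.$$

Letting $r\to\infty$ and then $\epsilon\to0$, we see that the upper limit of the left side of \eqref{eq:mixed} is at most $\DD\cdot\LL^n=a\LL^{n+1}+\kappa\KK\cdot\LL^n+\ell V$. As $\Psi$ is continuous and bounded below on $\Xval$, we have $\liminf\int\Psi\,d\nu_r\ge\int\Psi\,d\nu$. With \eqref{eq:limit} this gives \eqref{eq:goal}.
\end{proof}

\begin{lem}\label{lem:lower}
$\Theta\ge A$ almost everywhere with respect to $\nu$.
\end{lem}

\begin{proof}
\emph{Step 1: peak sections.} Let $\theta$ be an FS function for some $eL$ and let $\delta>0$ be rational. We claim that for almost every $v$ there are $\epsilon\in\QQ_{>0}$, an index $r$ and an FS function $\psi$ for $L$ with
\begin{equation}\label{eq:peak}
\psi+\epsilon\theta\le(1+e\epsilon)\varphi_r\ \text{ on }\Xan,\qquad(\psi+\epsilon\theta)(v)\ge(1+e\epsilon)\varphi(v)-\delta\epsilon.
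\end{equation}
Adding a constant, assume that $\theta\ge0$. For small $\epsilon$ the function $f=(1+e\epsilon)\varphi_r-\epsilon\theta$ is non-negative. Apply (D) with $\gamma=eL(\varphi_r)-(eL)(\theta)$, and then (C) to $\chi_f$. For $r$ large we obtain an FS function $\psi\le f$ with
$$\E(\psi)\ge\LL^{n+1}+(n+1)\epsilon\int(e\varphi-\theta)\,d\nu-O(\epsilon^2).$$
By \eqref{eq:limit}, the non-negative function $(1+e\epsilon)\varphi-\epsilon\theta-\psi$ has integral $O(\epsilon^2)$. It therefore exceeds $\delta\epsilon$ only on a set of measure $O(\epsilon/\delta)$. Letting $\epsilon\to0$ proves the claim.

\smallskip
\emph{Step 2: Wronskians.} For $j\ge1$ put $N=\binom{n+j}{n}$ and $\kappa=\binom{n+j}{n+1}=jN/(n+1)$. Given $s_1,\dots,s_N\in R_a$, the exterior product of their $j$-jets is a rational section $\Wr(s)$ of $NaL+\kappa K$. We claim that if $s_i\in I_{a,\lambda_i}$, then $\Wr(s)$ has weight $\sum\lambda_i$.

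Work on the smooth locus of $\bar\X$, whose complement has codimension at least two. Let $P^j$ be the bundle of $j$-jets of $a\LL$ over $k$. For a local coordinate $x$ on $C$, multiplication by $1\otimes x-x\otimes1$ maps $P^{j-1}$, which has rank $\kappa$, into $P^j$. Wedge the jets of lifts of the $s_i$ with the image of a basis of $P^{j-1}$. The result is a regular section of
$$\det P^j-\det P^{j-1}-\kappa\,\pi^*K_C=Na\LL+\kappa K_{\bar\X/C}.$$
Where $\pi$ is smooth this is the fibrewise Wronskian. It is therefore independent of $x$ and $\OO_C$-multilinear. Since $\KK\ge K_{\bar\X/C}$, the claim follows.

\smallskip
\emph{Step 3.} Let $v$ be a valuation of $k(Y)$ for which Step 1 holds for all of the countably many pairs $(\theta,\delta)$. Take $y$ with $\dlog y\ne0$, and write $y_i=\sigma_i/\sigma_0$ on $Y$ with $\sigma_i\in R_e$. Fix $\delta$, and give $\sigma_i$ a rational weight $\lambda_i$ with $|\lambda_i-v(\sigma_i)|\le\delta$. Adding sections of very negative weight, we obtain an FS function $\theta$ for $eL$ with $\theta(v)\le\delta$. Take $\epsilon$, $r$ and $\psi$ as in \eqref{eq:peak}.

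One of the weighted sections $(G,\lambda)$ defining $\psi$, with $G\in R_m$, satisfies $m\psi(v)=\lambda-v(G)$. Replacing it by a power, we can make $j=\epsilon m$ an arbitrarily large integer and $a=m+ej$ divisible by $r$. For $\alpha\in\mathbb N^{n+1}$ with $|\alpha|=j$, put
$$s_\alpha=G\sigma^\alpha\in R_a,\qquad \Lambda_\alpha=\lambda+\sum\alpha_i\lambda_i.$$
The first part of \eqref{eq:peak} gives $\chi_{\varphi_r}(s_\alpha)\ge\Lambda_\alpha$. By (B), $s_\alpha$ then lies in some $I_{a,i}$ with $i\ge\Lambda_\alpha-C_5$, where $C_5$ is independent of $j$. The second part gives
$$\Lambda_\alpha-v(s_\alpha)\ge a\varphi(v)-3\delta j.$$

On $Y$, the $s_\alpha$ are $G\sigma_0^j$ times the monomials in $y$ of degree at most $j$. The matrix of Hasse derivatives of these monomials is unitriangular, and their product is $(y_1\cdots y_n)^\kappa$. So in every characteristic
$$\Wr(s_\alpha)=\pm\Big(\prod_\alpha s_\alpha\Big)(\dlog y)^\kappa.$$
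By Step 2, $\Theta(v)\ge-v(\dlog y)-(n+1)(3\delta+C_5/j)$. Let $j\to\infty$, then $\delta\to0$, and take the supremum over $y$.
\end{proof}

With $A_+=\max\{A,-N_0\}$, the two lemmas and \eqref{eq:cmbound} give
\begin{equation}\label{eq:entropy}
\mu\LL^{n+1}+(n+1)\Big(\RR_\infty+\int A_+\,d\nu\Big)\le\deg\LCM.
\end{equation}

\section{Positivity of the CM line on the semistable locus}

\begin{thm}\label{thm:approx}
Let $(\X,\LL)$ be a family over a smooth projective curve, over an algebraically closed field of any characteristic. Let $(X,L)$ be a fibre which is reduced and of pure dimension. Then there are test configurations $\Z_i$ for $(X,L)$ and integers $d_i\ge1$ such that
$$\limsup_i\frac{\deg\LCM(\Z_i)}{d_i}\le\deg\LCM(\X,\LL),\qquad\lim_i\frac{J(\Z_i)}{d_i}=J(\X,\LL).$$
\end{thm}

\begin{proof}
The data descend to a countable algebraically closed subfield, and the invariants are unchanged by extension of the field. The statement is also unaffected by twisting $\LL$ by fibres or replacing it by a multiple. So we may work in the setting of Section \ref{sec:entropy}. The function $\hat A=A_++N_0$ is non-negative and lower semicontinuous, and is $\nu$-integrable by \eqref{eq:entropy}. Fix a small rational $\epsilon>0$. The implied constants below do not depend on $\epsilon$.

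\smallskip
\emph{Step 1: a function vanishing along the singular divisors.} Choose $r_0$ with $\E(\varphi_{r_0})\ge\LL^{n+1}-\epsilon^2$ and $\max\varphi_{r_0}\ge\tau-\epsilon$. Let $\xi\in R_e$, independent of $\epsilon$, be a non-zero-divisor vanishing on the singular locus. Put
$$\psi_0=\max\{(1-\epsilon^2)\varphi_{r_0}-\epsilon^2v(\xi)/e,\ 0\}.$$
This is an FS function with $0\le\psi_0\le\varphi_{r_0}$ and $\max\psi_0=\tau-O(\epsilon)$. By (A) and \eqref{eq:cln},
\begin{equation}\label{eq:psi0}
\E(\psi_0)\ge\LL^{n+1}-O(\epsilon^2).
\end{equation}
For singular $P$ and $\ell\ge e\tau/\epsilon^2$ we have $\psi_0(\ell\ord_P)=0$.

\smallskip
\emph{Step 2: a finite set of valuations.} Apply Proposition \ref{prop:smoothing} to $\psi_0$ at each point where $A$ is finite. We obtain finitely many points $v_i$ with open neighbourhoods $U_i\subset\Xval$ such that:
\begin{itemize}
\item $\nu(\bigcup U_i)>V-\epsilon^2$, and $\hat A>\hat A(v_i)-\epsilon$ on $U_i$;
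\item for each divisorial $w\in U_i$ there is a divisorial $w_i'$ with $w_i'\le w$ on sections, $\psi_0(w_i')=\psi_0(w)$ and $\hat A(w_i')\le\hat A(v_i)+\epsilon$.
\end{itemize}
Choose continuous functions $\vartheta_i\ge0$, vanishing outside $U_i$, with $\sum\vartheta_i\le1$ and $\int\sum\vartheta_i\,d\nu>V-\epsilon^2$. By weak convergence we may fix $r\ge r_0$ with
\begin{equation}\label{eq:partition}
\int\sum\vartheta_i\,d\nu_r>V-\epsilon^2,\qquad\sum_i(\hat A(v_i)+\epsilon)\int\vartheta_i\,d\nu_r\le\int\hat A\,d\nu+3\epsilon V.
\end{equation}

Let $S_0$ consist of the trivial valuations together with the $w_i'$, for all $i$ and all atoms $w\in U_i$ of $\nu_r$. Let $S_1$ consist of the $\ell\ord_P$ with $P$ singular, where the integer $\ell\ge e\tau/\epsilon^2$ is so large that $S_1$ is disjoint from $S_0$. On $S=S_0\cup S_1$ define
$$u=\psi_0+\epsilon\hat A\ \text{ on }S_0,\qquad u=\psi_0=0\ \text{ on }S_1.$$
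Let $\psi_j$ and $m_w$ be given by Proposition \ref{prop:regularise}. The trivial valuations show that $\psi_j\le\tau+\epsilon N_0$.

\smallskip
\emph{Step 3: the entropy.} If $w\in U_i$ is an atom of $\nu_r$, then
$$\psi_j(w)\le\psi_j(w_i')\le\psi_0(w)+\epsilon(\hat A(v_i)+\epsilon).$$
As $\psi_0\le\varphi_r$, it follows from (A) at $\varphi_r$ and from \eqref{eq:partition} that
\begin{equation}\label{eq:energy}
\E(\psi_j)\le\LL^{n+1}+(n+1)\epsilon\int\hat A\,d\nu+O(\epsilon^2).
\end{equation}
On the other hand, (A) at $\psi_j$ gives $(n+1)\int(\psi_j-\psi_0)\,d\MA(\psi_j)\le\E(\psi_j)-\E(\psi_0)$. Let $j\to\infty$, and use Proposition \ref{prop:regularise}(1), \eqref{eq:psi0} and \eqref{eq:energy}. After dividing by $(n+1)\epsilon$ we get
$$\sum_{w\in S_0}m_w\hat A(w)\le\int\hat A\,d\nu+O(\epsilon).$$
On $S_1$ we have $A\le0$ and $w(\xi)\ge\ell$, so $\sum_{S_1}m_w=O(\epsilon^2)$ by \eqref{eq:cln}. Proposition \ref{prop:regularise}(2) now shows that, for large $j$,
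$$\int A\,d\MA(\psi_j)\le\int A_+\,d\nu+O(\epsilon).$$

\smallskip
\emph{Step 4: conclusion.} Fix such a $j$ and write $\psi=\psi_j$. Since $\psi\ge\psi_0$, we have $\E(\psi)=\LL^{n+1}+O(\epsilon)$ and $\max\psi=\tau+O(\epsilon)$. Apply Lemma \ref{lem:continuity} to $\psi_0\le\psi$ and to $\psi_0\le\varphi_{r'}$ for all $r'\ge r_0$. It shows that $\RR(\psi)\to\RR_\infty$ as $\epsilon\to0$. By \eqref{eq:entropy},
$$\M(\psi)\le\deg\LCM(\X,\LL)+o(1).$$
As $\psi$ vanishes on $S_1$, Lemma \ref{lem:DF} provides the required test configurations.
\end{proof}

\begin{thm}\label{thm:positivity}
Let $(X,L)$ be a reduced polarised scheme of pure dimension $n\ge1$, over an algebraically closed field of any characteristic. The following are equivalent.
\begin{enumerate}
\item $(X,L)$ is K-semistable.
\item For every family $\X\to B$ with fibre $(X,L)$ over a point $b$, the CM line has non-negative degree on every complete irreducible curve in $B$ through $b$.
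\end{enumerate}
If they hold, then $\LCM$ is pseudoeffective for every such family over a projective variety $B$.
\end{thm}

\begin{proof}
Test configurations are families over $\PP^1$, so (2) implies (1). For the converse, pull back to the normalisation of the curve and apply Theorem \ref{thm:approx}.

Suppose that (2) holds and that $\LCM$ is not pseudoeffective on $B$. By the duality theorem of \cite{BDPP}, which is valid in any characteristic \cite[Theorem 2.22]{FL}, there are a birational model $B'\to B$ and an ample $H$ on $B'$ with $\LCM\cdot H^{\dim B-1}<0$. Blowing up a point above $b$ and perturbing $H$, we may assume that a divisor of $B'$ maps to $b$. A general complete intersection curve of multiples of $H$ is irreducible and meets this divisor. Its image in $B$ contradicts (2).
\end{proof}

Theorem \ref{thm:approx} also applies to unstable fibres, where the constant $\sigma$ below is negative.

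\begin{cor}
Let $(X,L)$ be reduced of pure dimension and let $\sigma\in\mathbb R$. The inequality $\deg\LCM\ge\sigma J$ holds for all families over smooth projective curves having $(X,L)$ as a fibre if and only if it holds for all test configurations of $(X,L)$.\qed
\end{cor}

\begin{rmk}\label{rmk:earlier}\
\begin{enumerate}
\item An asymptotically Hilbert semistable variety is K-semistable \cite{RT}, so Theorem \ref{thm:positivity} strengthens the theorem of Fine and Ross \cite{FR}.

\item In characteristic zero, positivity is known for families of constant scalar curvature K\"ahler manifolds \cite{FS}, stable varieties \cite{PX}, K-semistable Fano varieties \cite{CP,XZ} and specially K-semistable varieties \cite{Hat2}. Several of these papers also prove strict positivity under stronger hypotheses, which we do not address. In characteristic $p$, Patakfalvi \cite{Pat} proved semipositivity theorems for $K_{\X/B}$ when the fibres are sharply $F$-pure. Theorem \ref{thm:positivity} needs no such assumption. For instance, it gives $(-K_{\X/C})^{n+1}\le0$ in every characteristic for a $\QQ$-Gorenstein Fano family with one K-semistable fibre.

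\item Filtering the ring of a fibre by means of the family is the method of \cite{CP,XZ,Hat2}, where the Harder--Narasimhan filtration is used. Hattori \cite{Hat1} pointed out that the obstacle to passing from such filtrations to test configurations is the regularisation of entropy, conjectured by Boucksom and Jonsson. Trusiani \cite{Tru} proved that conjecture for complex manifolds. Proposition \ref{prop:regularise} is a version of his result for singular schemes in any characteristic. It follows the scheme, due to Li \cite{Li}, of combining a discrepancy bound with orthogonality, but obtains the bound from closure under Taylor operators in place of multiplier ideals.

\item Divisorial filtrations and their measures were developed in \cite{BJ2}. Perturbing a potential by $\epsilon A$, as in Step 2 of the proof of Theorem \ref{thm:approx}, is suggested by the log discrepancy models of Darvas and Zhang \cite{DZ}. Proposition \ref{prop:smoothing} is an algebraic analogue of smoothing by suprema over small polydiscs, as in Demailly's regularisation of currents.
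\end{enumerate}
\end{rmk}

\section{An example with a non-reduced fibre}

We show that reducedness is needed in Theorem \ref{thm:positivity}, even for a generically smooth curve.

\begin{example}
Let $Y$ be a smooth projective curve of genus $g\ge2$, with a polarisation $L$ of degree $V$. Let $\X$ be the scheme with structure sheaf $\OO_{Y\times Y}\oplus\OO_\Delta$, where $\Delta$ is the diagonal and $\OO_\Delta$ has square zero. Regard it as a family over the second factor, and let $\LL$ be the pull-back of $L$ from the first. Then $\deg\pi_*(m\LL)=mV$, so \eqref{eq:weights} gives
$$\deg\LCM=-4V<0.$$

Each fibre $X$ is a copy of $Y$ with an embedded point, and we claim that it is K-semistable. Let $(\Z,\LL)$ be a test configuration for $X$. Then $\Z_{\mathrm{red}}$ is a test configuration for $Y$, with invariants $\tau$ and $J\ge0$. The nilradical of $\OO_\Z$ is a line bundle on a section $\Sigma$, and $\LL\cdot\Sigma\le\tau$. By \eqref{eq:weights},
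$$\deg\LCM(\Z)=\deg\LCM(\Z_{\mathrm{red}})+4\Big(\frac{\LL^2}{2V}-\LL\cdot\Sigma\Big)\ge\deg\LCM(\Z_{\mathrm{red}})-\frac{2J}V.$$
On any model, the relative canonical divisor over $Y\times\PP^1$ is effective. The pull-back of $K_Y$ has degree $(2g-2)\tau$ against $\LL$. So \eqref{eq:intersection} gives
$$\deg\LCM(\Z_{\mathrm{red}})\ge\frac{2-2g}{V}\,\LL^2+2(2g-2)\tau=\frac{(2g-2)J}{V}.$$
Hence $\deg\LCM(\Z)\ge(2g-4)J/V\ge0$, as claimed.
\end{example}

\end{document}
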